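\documentclass[acmsmall,natbib=false,nonacm=true]{acmart}
\usepackage{enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newenvironment{claimproof}{\par\noindent\textit{Proof.}\ }{\hfill$\triangle$\par\medskip}
\newcommand{\ind}{\mathbin{\perp\!\!\!\perp}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Eq}{\operatorname{Eq}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sq}{\mathsf{q}}

\begin{document}

\title{The Laws of Conditional Independence in Multiteam Semantics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiteam semantics evaluates statements of statistical independence on finite bags of assignments, whereas probability theory evaluates them on distributions. We study the laws of conditional independence in both settings, that is, the valid implications between independence atoms, with no bound on the number of values of a variable.

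We show that the two settings have different laws. There is an implication on 21 variables that holds in every multiteam but fails for a strictly positive distribution of bits. Hence not every conditional independence structure has a representation with rational probabilities, which answers a question of Mat\'u\v{s}. More generally, the laws for weights in a field $K\subseteq\R$ determine, and are determined by, the existential theory of the ordered field $K$.

We also show that the laws are not recursively enumerable for any class of distributions that contains the multiteams of full support. This holds already for atoms with at most three variables. It settles the implication problem for strictly positive distributions and for arbitrary probability spaces, and excludes a complete effective calculus in both cases.
\end{abstract}

\maketitle

\section{Introduction}

Logics of dependence and independence interpret a formula on a whole table of data. In team semantics the table is a set of assignments. In multiteam semantics \cite{DHKMV18,GW22} it is a bag, so that rows can be counted and independence can be given its statistical meaning. Gr\"adel and Wilke \cite{GW22} developed such logics systematically as a tool for reasoning about probabilities and statistical independence. They also replaced multiplicities by real weights, which leads to probabilistic team semantics \cite{DHKMV18a}.

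The most basic reasoning task in any of these frameworks is to determine whether finitely many conditional independence atoms imply a further one. We call the valid implications the \emph{laws} of conditional independence. Two questions about them are fundamental.

The first is whether counting is enough, that is, whether multiteams obey the same laws as probability distributions. Up to scaling, multiteams are the finite distributions with rational probabilities. These are dense among all finite distributions, but independence is expressed by equations, and density does not provide rational solutions of equations. The question whether rational probabilities always suffice goes back to Mat\'u\v{s} \cite{Matus99}. Its difficulty is that the number of values is unbounded. An equation that independence atoms impose on bits need not survive when the variables may take more values.

The second question is whether the laws can be axiomatised. For finite distributions the answer is negative, by the undecidability theorems of Li \cite{Li23} and of K\"uhne and Yashfe \cite{KY22}. Their proofs rest on functional dependencies and on finiteness, and leave two standard settings aside. One is that of strictly positive distributions, the usual assumption in the theory of graphical models \cite{Pearl88}, where functional dependencies become trivial. The other is that of arbitrary random variables. Here one might hope for a complete calculus, since the laws for teams become recursively enumerable once infinite teams are admitted.

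\subsection*{Objectives of this paper}
We answer both questions negatively, by proving the following results.
\begin{itemize}
\item The laws of conditional independence depend on the field of weights as strongly as possible. Every existential sentence about ordered fields can be translated into an implication that has a counterexample with weights in $K$ exactly if the sentence is true in $K$ (Theorem~\ref{thm:universal}). In particular, every real algebraic number can be forced into the field of weights.
\item Every Turing machine can be translated into an implication between atoms with at most three variables. If the machine does not halt, the implication holds in all probability spaces. If it halts, the implication fails in a multiteam of full support (Theorem~\ref{thm:halting}). Thus no class of distributions between these extremes has recursively enumerable laws.
\item Irrational weights are needed even in the absence of zero probabilities. We give an implication on 21 variables that holds in all multiteams and fails for a strictly positive distribution of bits (Theorem~\ref{thm:golden}).
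\end{itemize}
For the first result we simulate bits by direct decompositions of a finite set. For the other two we read independence atoms as equations between operators, and show that small solutions of these equations come from distributions.

\subsection*{Related work}
The implication problem is decidable for marginal atoms \cite{GPP91} and for atoms that involve all variables \cite{GP93}. The first of these results shows that Theorem~\ref{thm:halting} is optimal in the number of conditioning variables. Studen\'y \cite{Studeny92} proved that the general problem has no finite axiomatisation, and Herrmann \cite{Herrmann95} proved undecidability of its relational counterpart. We do not use the results of \cite{Herrmann95,KY22,Li23}. As far as we know, the strictly positive case, the case of arbitrary probability spaces and the rationality question were all open.

For scalar Gaussian variables, Boege \cite{Boege22} proved universality theorems and answered the rationality question negatively. For logics with quantifiers, disjunction and first-order literals, independence is known to express real arithmetic \cite{DHKMV18a,HKVV20}, and our Lemma~\ref{lem:boolean} is in that spirit. In these settings the form of a distribution is fixed or can be controlled by the formula. Independence atoms alone give no such control.

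We borrow several classical ideas. The description of dependence by conditional expectation operators underlies the theory of maximal correlation \cite{Renyi59}, and Section~\ref{sec:golden} uses the mechanism behind its tensorisation \cite{Wits75}. Lemma~\ref{lem:glue} is an application of the orthogonal decomposition of Hoeffding \cite{Hoeffding48}. The exchange maps in Section~\ref{sec:field} are the decomposition operations of universal algebra \cite{MMT87}. The atom (A5) there comes from a well-known example on four variables (see \cite{MS95}).

\section{Independence Atoms for Weighted Teams}

\begin{defn}
Let $K$ be a subfield of $\R$. A \emph{$K$-team} is a pair $M=(X,m)$, where $X$ is a finite non-empty set of assignments with a common finite domain of variables and $m\colon X\to K_{>0}$. Normalising $m$ gives a probability distribution $\Pr$ on $X$. We call $M$ \emph{positive} if $X$ contains every combination of values of the individual variables. A \emph{multiteam} is a $\Q$-team with integer weights.
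\end{defn}

The values of the variables are arbitrary, and by a value of a tuple we mean one that occurs in $X$. The atom $\bar x\ind_{\bar z}\bar y$ holds in $M$ if, for all $\bar a,\bar b,\bar c$,
\[
\Pr(\bar x\bar y\bar z=\bar a\bar b\bar c)\cdot\Pr(\bar z=\bar c)=\Pr(\bar x\bar z=\bar a\bar c)\cdot\Pr(\bar y\bar z=\bar b\bar c).
\]
Since only $\Pr$ matters, we need not distinguish between multiteams and $\Q$-teams. An atom is \emph{marginal} if $\bar z$ is empty, and \emph{disjoint} if its three tuples are pairwise disjoint. A \emph{Markov atom} is an atom $x\ind_y z$ with three distinct single variables.

We write $\dep(\bar z,\bar y)$ for $\bar y\ind_{\bar z}\bar y$, which says that $\bar y$ is a function of $\bar z$. Mutual independence of $x_1,\dots,x_n$ given $\bar z$ is the conjunction of the atoms $x_1\dots x_{j-1}\ind_{\bar z}x_j$. We shall often use two simple facts. Independent tuples take their values in all combinations. An atom remains true if variables outside its conditioning tuple are replaced by functions of themselves.

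\begin{defn}
An \emph{implication} is a pair $(\Sigma,\sigma)$ of a finite set of atoms and an atom. A \emph{counterexample} satisfies $\Sigma$ but not $\sigma$. We write $\Sigma\vDash_K\sigma$ if no $K$-team is a counterexample. The implication is \emph{valid in all probability spaces} if no family of random elements is a counterexample, where conditional independence refers to the generated $\sigma$-algebras.
\end{defn}

The \emph{conditional independence structure} of a distribution is the set of disjoint atoms that it satisfies. The next lemma shows that nothing is lost by the restriction to disjoint atoms. It rests on the familiar double Markov argument; a reduction of this kind also appears in \cite{Li23}.

\begin{lem}\label{lem:disjoint}
Let $\sigma$ be an atom $x\ind y$ with distinct variables $x,y$. From any finite $\Sigma$ one can compute a finite set $\Sigma'$ of disjoint atoms such that, for every $K$, we have $\Sigma\vDash_K\sigma$ if, and only if, $\Sigma'\vDash_K\sigma$.
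\end{lem}
\begin{proof}
We may assume that in each atom of $\Sigma$ the conditioning tuple is disjoint from the other two. For every variable $u$ introduce a copy $u'$, and let $\bar r_u$ list all variables and copies other than $u,u'$. Let $\Sigma'$ contain $\bar x\ind_{\bar z}\bar y'$ for each atom $\bar x\ind_{\bar z}\bar y$ of $\Sigma$, and for each $u$ the two atoms $u\ind_{u'}\bar r_u$ and $u'\ind_u\bar r_u$. A counterexample to $(\Sigma,\sigma)$ becomes one to $(\Sigma',\sigma)$ by setting $u'=u$.

Conversely, take a counterexample to $(\Sigma',\sigma)$ and fix $u$. For an assignment $s$, let $u^*(s)$ be the conditional distribution of $\bar r_u$ given $u=s(u)$. By the two atoms for $u$, it is also the conditional distribution given $u'=s(u')$. So $u^*$ is a function of $u$ and a function of $u'$. Moreover, the distribution of $\bar r_u$ given $u^*=\mu$ is $\mu$.

Replace both $u$ and $u'$ by $u^*$. The two atoms for $u$ become trivial. Atoms with neither $u$ nor $u'$ in the conditioning tuple remain true. Every other atom has $u$ in its conditioning tuple and its remaining variables in $\bar r_u$. It therefore states a property of each of the distributions $\mu$, and remains true as well. If $u=x$, then $\sigma$ says that all the $\mu$ have the same marginal on $y$, and similarly if $u=y$. So $\sigma$ remains false. After treating all variables in turn we have a $K$-team with $u=u'$ throughout, which is a counterexample to $(\Sigma,\sigma)$.
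\end{proof}

\section{The Field of Weights}\label{sec:field}

\begin{thm}\label{thm:universal}
From every existential sentence $\psi$ in the language of ordered rings one can compute an implication $(\Sigma,\sigma)$ between disjoint atoms such that, for every subfield $K$ of $\R$,
\[
K\vDash\psi\quad\Longleftrightarrow\quad\Sigma\nvDash_K\sigma .
\]
\end{thm}

We first translate $\psi$ into a statement about bits. The main step is then to remove the assumption that the variables are bits.

\subsection{Boolean systems}

\begin{defn}
A \emph{Boolean system} consists of variables $x_1,\dots,x_n$, a non-empty relation $R\subseteq\{0,1\}^n$ and a finite set $\Gamma$ of marginal atoms. A \emph{$K$-solution} is a $K$-team that has all its assignments in $R$, satisfies $\Gamma$, and in which $x_1$ is not constant.
\end{defn}

Boolean expressions may be used in $\Gamma$, since we can name them by new variables and record their definitions in $R$. Let $\operatorname{sel}(s,u,v)$ be $u$ if $s=1$, and $v$ otherwise. Suppose that the bit $s$ is not constant and is independent of the pair of bits $(u,v)$. By conditioning on $s$ we see that
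\begin{equation}\label{eq:bits}
\begin{aligned}
(u\oplus s)\ind s\ &\Longleftrightarrow\ \Pr(u=1)=\tfrac12,\\
\operatorname{sel}(s,u,v)\ind s\ &\Longleftrightarrow\ \Pr(u=1)=\Pr(v=1).
\end{aligned}
\end{equation}

\begin{exa}
Require that $x_1,u,v$ are mutually independent, and that $\operatorname{sel}(x_1,u,v)$ and $(u\wedge v)\oplus x_1$ are each independent of $x_1$. Every solution has $\Pr(u=1)=1/\sqrt2$.
\end{exa}

\begin{lem}\label{lem:boolean}
From $\psi$ one can compute a Boolean system that has a $K$-solution if, and only if, $K\vDash\psi$.
\end{lem}
\begin{proof}
Remove negations by trichotomy and write each variable as a difference of non-negative ones. Replace each inequality $t>0$ by $ut=1$ with a new variable $u\geq0$, and combine the equations by products and sums of squares. This gives one polynomial equation that is solvable in $K_{\geq0}$ exactly if $K\vDash\psi$. Homogenising with a new variable $p_0$ and scaling, we obtain an equation
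\[
P(p_0,\dots,p_m)=Q(p_0,\dots,p_m),
\]
to be solved in $K\cap[0,1]$ with $0<p_0<1$. Here each of $P$ and $Q$ is a sum of at most $2^k$ monomials with coefficient $1$, all of the same degree $d\geq1$.

Take bits $x_{ij}$ for $0\leq i\leq m$ and $1\leq j\leq d$, and bits $s_0,\dots,s_k$. Require them to be mutually independent, and let $x_{01}$ be the variable that must not be constant. Define a Boolean expression $f$ as follows. The values of $s_1,\dots,s_k$ select a summand $p_{i_1}\cdots p_{i_d}$ of $P$, and then $f=x_{i_11}\wedge\dots\wedge x_{i_dd}$. If they select no summand, then $f=0$. Define $g$ from $Q$ in the same way.

By \eqref{eq:bits} we can require that every $s_l$ is fair. Using $s_0$ as the selector, we can further require that $x_{ij}$ has the same distribution as $x_{i1}$, and that $f$ has the same distribution as $g$. With $p_i=\Pr(x_{i1}=1)$ the last condition reads $2^{-k}P(\bar p)=2^{-k}Q(\bar p)$. Hence the $K$-solutions of the system correspond to the required solutions of the equation.
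\end{proof}

\subsection{Simulating bits}

\begin{prop}\label{prop:simulate}
From every Boolean system one can compute an implication $(\Sigma,\,y^0\ind y^1)$ such that, for every $K$, the system has a $K$-solution if, and only if, $\Sigma\nvDash_K y^0\ind y^1$.
\end{prop}

Let us explain the idea first. Independence atoms cannot say that a variable has only two values, because they are preserved under independent products of teams. We therefore allow for products. A new variable $a$ ranges over a product set, and a value of $x_j$ is read as a division of the factors into two groups. Any single factor then turns $x_j$ into a true bit. There are two difficulties. Different assignments might decompose the range of $a$ in incompatible ways, and the division given by $x_1$ might be constant although $x_1$ is not. A mask $c$ resolves the first difficulty, and the atom (A5) the second.

\begin{proof}
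Let $V=\{x_1,\dots,x_n,c,d_1,\dots,d_n\}$, and let $\bar v$ list $V$. Let $R^+$ be the set of all $t\colon V\to\{0,1\}$ with $(t(x_1),\dots,t(x_n))\in R$ and $t(d_j)=t(x_j)\oplus t(c)$ for all $j$. We use further variables $a$, $z_t$ for $t\in R^+$, and $y_v^i$ for $v\in V$ and $i\in\{0,1\}$. The tuple $\bar z$ lists all $z_t$, and $\bar z_v^i$ lists those with $t(v)=i$. Put $y^i:=y^i_{x_1}$. The set $\Sigma$ consists of the following atoms.
\begin{enumerate}[label=(A\arabic*)]
\item The atoms of $\Gamma$, the atom $c\ind x_1\dots x_n$, and $d_j\ind x_j$ for all $j$.
\item $a\ind\bar v$.
\item Mutual independence of the $z_t$ given $\bar v$, together with $\dep(\bar va,\bar z)$ and $\dep(\bar v\bar z,a)$.
\item $\dep(va,y_v^i)$, $\dep(\bar vy_v^i,\bar z_v^i)$ and $\dep(\bar v\bar z_v^i,y_v^i)$, for all $v$ and $i$.
\item $y^0\ind_a y^1$.
\end{enumerate}

Assume that the system has a $K$-solution. Add independent fair bits $c$ and $a$, and put $d_j=x_j\oplus c$. Let $z_t=a$ if $\bar v$ takes the value $t$, and $z_t=0$ otherwise. Let $y_v^i$ be the indicator of the event $v=a=i$. Then (A1)--(A3) are clear. Given $\bar v$, both $y_v^i$ and $\bar z_v^i$ are equivalent to $a$ if $v=i$, and both are constant otherwise. This gives (A4). Given $a$, one of $y^0,y^1$ is constant, which gives (A5). But $y^0$ and $y^1$ indicate disjoint events of positive probability, so they are not independent.

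For the converse, let a $K$-team be a counterexample. Let $A$ be the set of values of $a$, and $\Omega$ the set of values of $\bar v$. By (A2), all pairs in $\Omega\times A$ occur. For fixed $\omega\in\Omega$, the atoms (A3) make each $z_t$ a function of $a$, and these functions form a bijection from $A$ onto the product of their ranges. We call them the \emph{$\omega$-coordinates} of $A$.

For a value $\xi$ of $v$, let $E^i_{v,\xi}$ be the equivalence relation on $A$ that relates $\alpha$ and $\beta$ if $y_v^i$ has the same value at $(\xi,\alpha)$ and at $(\xi,\beta)$. By (A4), for every $\omega$ with $\omega(v)=\xi$,
\begin{equation}\label{eq:coord}
\alpha\mathrel{E^i_{v,\xi}}\beta\quad\Longleftrightarrow\quad\text{$\alpha$ and $\beta$ agree in all $\omega$-coordinates $t$ with $t(v)=i$.}
\end{equation}
Let $S_{v,\xi}$ be the involution of $A\times A$ that exchanges, between the two components, all $\omega$-coordinates $t$ with $t(v)=1$. The first component of $S_{v,\xi}(\alpha,\beta)$ is the unique element that is $E^0_{v,\xi}$-related to $\alpha$ and $E^1_{v,\xi}$-related to $\beta$, and symmetrically for the second. Hence $S_{v,\xi}$ does not depend on the choice of $\omega$.

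We say that a map of $A\times A$ \emph{preserves} an equivalence relation $E$ if it sends componentwise $E$-related pairs to componentwise $E$-related pairs. This property is closed under composition. Computing in $\omega$-coordinates, we find for every $\omega\in\Omega$:
\begin{enumerate}[label=(\roman*)]
\item $S_{v,\omega(v)}$ preserves $E^i_{u,\omega(u)}$, for all $u,v\in V$ and both $i$;
\item $S_{d_j,\omega(d_j)}=S_{x_j,\omega(x_j)}\circ S_{c,\omega(c)}$.
\end{enumerate}
Let $\mathcal E$ be the set of all relations $E^i_{x_k,\xi}$, where $i$, $k$ and $\xi$ are arbitrary.

\begin{claim}\label{cl:preserve}
Every map $S_{x_j,\xi}$ preserves every $E\in\mathcal E$.
\end{claim}
\begin{claimproof}
Write $E=E^i_{x_k,\omega(x_k)}$ with $\omega\in\Omega$, and let $\xi'=\omega(x_j)$. By (i), $S_{x_j,\xi'}$ preserves $E$. Every value $\gamma$ of $c$ occurs together with $\omega(x_k)$, so by (i) every $S_{c,\gamma}$ preserves $E$ too. Since $d_j\ind x_j$, there are $\omega_1,\omega_2\in\Omega$ that agree on $d_j$ and have $\omega_1(x_j)=\xi$ and $\omega_2(x_j)=\xi'$. By (ii),
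\[
S_{x_j,\xi}=S_{x_j,\xi'}\circ S_{c,\omega_2(c)}\circ S_{c,\omega_1(c)},
\]
and the claim follows.
\end{claimproof}

\begin{claim}\label{cl:varies}
There are $i\in\{0,1\}$ and values $\xi_0,\xi_1$ of $x_1$ with $E^i_{x_1,\xi_0}\not\subseteq E^i_{x_1,\xi_1}$.
\end{claim}
\begin{claimproof}
Otherwise the two relations $E^i:=E^i_{x_1,\xi}$ do not depend on $\xi$. Let $a_i$ be the $E^i$-class of $a$. By \eqref{eq:coord} and (A3), $a_0$ and $a_1$ are independent given $\bar v$, and hence independent by (A2). Moreover $y^i$ is a function of $(x_1,a_i)$. Since $a\ind x_1$, it follows that $\Pr(y^i=b_i\mid a)$ is a function $f_i(a_i)$, for any fixed $b_0,b_1$. By (A5),
\[
\Pr(y^0y^1=b_0b_1)=\mathbb E[f_0(a_0)f_1(a_1)]=\Pr(y^0=b_0)\Pr(y^1=b_1).
\]
So $y^0\ind y^1$ holds, contrary to the assumption.
\end{claimproof}

For $\alpha,\beta\in A$ let $D(\alpha,\beta)=\{E\in\mathcal E:\alpha\mathrel E\beta\}$. Among the pairs in $E^i_{x_1,\xi_0}\setminus E^i_{x_1,\xi_1}$ choose $(\alpha,\beta)$ such that $D(\alpha,\beta)$ is maximal under inclusion.

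\begin{claim}\label{cl:atom}
For all $j$ and all values $\xi$ of $x_j$, exactly one of $E^0_{x_j,\xi}$ and $E^1_{x_j,\xi}$ relates $\alpha$ and $\beta$.
\end{claim}
\begin{claimproof}
They do not both, because $\alpha\neq\beta$. Suppose that neither does, and let $\alpha'$ be the first component of $S_{x_j,\xi}(\alpha,\beta)$. If $E\in D(\alpha,\beta)$, then $(\alpha,\beta)$ is componentwise $E$-related to $(\alpha,\alpha)$, which is fixed by $S_{x_j,\xi}$. Claim~\ref{cl:preserve} thus gives $\alpha'\mathrel E\alpha$. Hence both $D(\alpha,\alpha')$ and $D(\alpha',\beta)$ contain $D(\alpha,\beta)$. Both inclusions are strict, since the first set contains $E^0_{x_j,\xi}$ and the second contains $E^1_{x_j,\xi}$. In particular, both $(\alpha,\alpha')$ and $(\alpha',\beta)$ lie in $E^i_{x_1,\xi_0}$. By transitivity, one of them lies outside $E^i_{x_1,\xi_1}$. This contradicts maximality.
\end{claimproof}

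Let $\chi_j(\xi)$ be the unique $l\in\{0,1\}$ such that $E^l_{x_j,\xi}$ does \emph{not} relate $\alpha$ and $\beta$, and consider the bits $\chi_1(x_1),\dots,\chi_n(x_n)$. Given $\omega\in\Omega$, pick an $\omega$-coordinate $t$ in which $\alpha$ and $\beta$ differ. By \eqref{eq:coord} we have $\chi_j(\omega(x_j))=t(x_j)$ for all $j$, so the tuple of bits lies in $R$. The atoms of $\Gamma$ are marginal and therefore pass to the functions $\chi_j(x_j)$. Finally, $\chi_1(\xi_0)=1-i$ and $\chi_1(\xi_1)=i$. All probabilities are sums of probabilities of the given team, so we have found a $K$-solution.
\end{proof}

Theorem~\ref{thm:universal} follows from Lemma~\ref{lem:boolean}, Proposition~\ref{prop:simulate} and Lemma~\ref{lem:disjoint}. It tells us exactly when two fields have the same laws.

\begin{cor}
Let $K$ and $L$ be subfields of $\R$.
\begin{enumerate}
\item Every law for $L$-teams is a law for $K$-teams if, and only if, every existential sentence true in the ordered field $K$ is true in $L$.
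\item For every real algebraic number $\vartheta$ there is an implication that has a counterexample over precisely those fields that contain $\vartheta$.
\item $K$-teams obey the same laws as $\R$-teams if, and only if, $K$ contains all real algebraic numbers.
\end{enumerate}
\end{cor}
\begin{proof}
For a fixed number of values, the existence of a counterexample is expressed by an existential sentence. This gives one direction of (1), and Theorem~\ref{thm:universal} gives the other. For (2), apply the theorem to the sentence that describes $\vartheta$ by its minimal polynomial and an isolating interval. Item (3) follows from (1), (2) and Tarski's transfer principle.
\end{proof}

\section{Independence Atoms as Operator Equations}\label{sec:operators}

We now prepare the tools for positive teams. A \emph{node} is a non-empty tuple of variables. In a given probability space, let $H_U$ be the real Hilbert space of square integrable functions of the node $U$ with mean zero, and let $P_U$ be the orthogonal projection onto $H_U$. We write $[U,V]\colon H_V\to H_U$ for the restriction of $P_U$. This operator has norm at most $1$, and its adjoint is $[V,U]$.

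\begin{lem}\label{lem:operators}
The following hold in every probability space.
\begin{enumerate}
\item $U\ind W$ if, and only if, $[U,W]=0$.
\item If $U\ind_VW$, then $[U,W]=[U,V][V,W]$.
\item If $U\ind W$, then $\|[U,V][V,W]\|\leq\frac12$ for every node $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Item (1) says that independence is the vanishing of all covariances. Under the hypothesis of (2), all $f\in H_U$ and $g\in H_W$ satisfy $\mathbb E[fg]=\mathbb E[\mathbb E(f\mid V)\,\mathbb E(g\mid V)]=\langle f,P_Vg\rangle$. For (3), we have $P_Ug=0$ for $g\in H_W$. Hence $P_UP_Vg=P_U(P_V-\frac12I)g$, and $P_V-\frac12I$ has norm at most $\frac12$.
\end{proof}

\subsection*{From matrices to positive teams}
For small operators, item (2) has a converse. Let every variable take values in $\{\pm1\}^m$. For a set $S$ of coordinates of the variables, let $\chi_S$ be the product of these coordinates. A \emph{table} $C$ assigns a real number $C(S)$ to every non-empty set $S$ of coordinates. For disjoint nodes $U,V$ it yields the matrix $C(U,V)$ with entries $C(S\cup S')$, where $S$ and $S'$ range over the non-empty sets of coordinates of $U$ and of $V$. We specify tables through these matrices, and all unspecified entries are $0$.

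A set of disjoint atoms $U\ind_VW$, each with three nodes, is \emph{separated} if the variables of one atom never meet all three nodes of another. For Markov atoms this just means that different atoms have different sets of variables.

\begin{lem}\label{lem:glue}
Let $\Sigma$ be a finite separated set of atoms and $m\geq1$. There is $\eta>0$ with the following property. Let $C$ be a table with entries of absolute value at most $\eta$ that vanishes on the sets within a single node of $\Sigma$, and such that
\[
C(U,W)=C(U,V)\,C(V,W)\qquad\text{for every atom $U\ind_VW$ of $\Sigma$.}
\]
Then some positive team satisfies $\Sigma$ and has $\mathbb E[\chi_S]=C(S)$ for every $S$ that does not meet all three nodes of any atom. Its weights lie in the field generated by the entries of $C$.
\end{lem}
\begin{proof}
Put $c_{UV}=\sum_{S,S'}C(S\cup S')\chi_S\chi_{S'}$, summed over the entries of $C(U,V)$. To an atom $U\ind_VW$ we associate the function $p_{UVW}=(1+c_{UV})(1+c_{VW})$. Averaging it over the values of $W$, of $U$ and of $V$ gives $1+c_{UV}$, $1+c_{VW}$ and $1+c_{UW}$, respectively. The last identity is the assumed matrix equation. Hence the coefficient of $\chi_S$ in $p_{UVW}$ is $C(S)$ whenever $S\neq\varnothing$ misses one of the three nodes.

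Define $\hat C$ like $C$, with one exception. If $S$ lies within the variables of an atom $U\ind_VW$ and meets all three of its nodes, let $\hat C(S)$ be the coefficient of $\chi_S$ in $p_{UVW}$. Since $\Sigma$ is separated, such an $S$ lies within no other atom. The function
\[
p=1+\sum\nolimits_{S\neq\varnothing}\hat C(S)\chi_S
\]
is positive for small $\eta$, and we use it as the weight function. Averaging over a coordinate deletes exactly the terms that contain it. So the marginal of $p$ on the variables of an atom is proportional to $p_{UVW}$, and this product form implies $U\ind_VW$. Finally, $\mathbb E[\chi_S]=\hat C(S)$.
\end{proof}

\subsection*{Ladders}
There is only one operator between any two nodes, so long products cannot be compared directly. We compare them after multiplication by a fixed operator. Fix variables $x,r,s$ and the atom $r\ind_sx$, and write $e:=[r,x]$.

A \emph{walk} is a sequence $\pi=(v_0,\dots,v_k)$ of nodes not containing $r$ or $s$, with $k\geq2$ and $v_0=x$, in which consecutive nodes are disjoint. Put $[\pi]=[v_0,v_1]\cdots[v_{k-1},v_k]$, and define $C(\pi)$ in the same way.

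\begin{defn}
A \emph{ladder} along $\pi$ with \emph{foot} $y_0\in\{r,s\}$ consists of new variables $y_1,\dots,y_k$ and the atoms
\[
y_{j-1}\ind_{v_{j-1}}v_j,\quad y_j\ind_{y_{j-1}}v_j\quad(1\leq j\leq k),\qquad y_j\ind_{y_{j-1}}y_0\quad(2\leq j\leq k).
\]
We call $y_k$ its \emph{top}. For two walks $\pi,\pi'$ with the same last node, $\Eq(\pi,\pi')$ consists of ladders along $\pi$ and $\pi'$ with foot $s$, which share their top $y$ but no other new variable, together with the atom $r\ind_ys$.
\end{defn}

\begin{lem}\label{lem:ladder}
The atoms of a ladder imply $[y_k,v_k]=[y_k,y_0][y_0,x][\pi]$. The atoms of $\Eq(\pi,\pi')$ together with $r\ind_sx$ imply $e[\pi]=e[\pi']$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:operators}, we have $[y_j,v_j]=[y_j,y_{j-1}][y_{j-1},v_{j-1}][v_{j-1},v_j]$, and for $j\geq2$ also $[y_j,y_0]=[y_j,y_{j-1}][y_{j-1},y_0]$. The first statement follows by induction. For the second, let $v$ be the common last node. Then $[r,y][y,v]=[r,y][y,s][s,x][\pi]=[r,s][s,x][\pi]=e[\pi]$, and the same holds for $\pi'$.
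\end{proof}

Conversely, suppose that a table is given along the walks. We extend it to the ladders as follows. Let $N$ be at least the length of every walk, let $\eps>0$ be rational, and put
\[
C(s,x)=\eps I,\qquad C(r,s)=\eps^{N+2}I,\qquad C(r,x)=\eps^{N+3}I.
\]
For a ladder of length $k$ let $\lambda_j=\eps^j$ for $0\leq j<k$, let $\lambda_k=\eps^N$, and let $\Pi_j$ be the product of the first $j$ factors of $C(\pi)$. For $1\leq j\leq k$ put
\begin{align*}
C(y_j,y_0)&=\lambda_jI,& C(y_{j-1},v_j)&=\lambda_{j-1}C(y_0,x)\Pi_j,\\
C(y_j,y_{j-1})&=(\lambda_j/\lambda_{j-1})I,& C(y_j,v_j)&=\lambda_jC(y_0,x)\Pi_j.
\end{align*}
For the top $y$ of $\Eq(\pi,\pi')$ put $C(r,y)=\eps^2I$. We call this the \emph{standard extension}.

Different ladders prescribe the same entries in only two places. At a foot they all prescribe $C(y_0,v_1)=C(y_0,x)C(x,v_1)$, which is consistent. At the top of $\Eq(\pi,\pi')$ the two prescriptions agree if $C(\pi)=C(\pi')$. Under this condition the standard extension satisfies the matrix equations of $r\ind_sx$ and of all atoms just introduced. Its entries are $O(\eps)$ as $\eps\to0$, provided that those along the walks are.

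\section{The Complexity of the Implication Problem}

\begin{thm}\label{thm:halting}
From every Turing machine $\mathcal T$ one can compute an implication $(\Sigma,\sigma)$ with the following properties. The conclusion and one premise are marginal atoms between two single variables, and all other premises are Markov atoms.
\begin{enumerate}
\item If $\mathcal T$ does not halt on the empty tape, then $(\Sigma,\sigma)$ is valid in all probability spaces.
\item If $\mathcal T$ halts on the empty tape, then some positive multiteam is a counterexample. So is some family of jointly Gaussian random vectors with non-singular covariance matrix.
\end{enumerate}
\end{thm}

The idea is to represent the letters of a monoid by operators of norm at most $\frac12$. A word that equals arbitrarily long words must then vanish. A word that equals only finitely many words survives in a nilpotent representation, and such a representation can be made as small as Lemma~\ref{lem:glue} demands.

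\subsection{Finite congruence classes}

A \emph{presentation} consists of a finite alphabet $\Delta$ and finitely many relations between non-empty words. Let $\equiv$ be the congruence on $\Delta^*$ that they generate. The following is a variant of Post's construction \cite{Post47}.

\begin{lem}\label{lem:post}
From $\mathcal T$ one can compute a presentation and a non-empty word $\gamma_0$ whose congruence class is finite if, and only if, $\mathcal T$ halts on the empty tape.
\end{lem}
\begin{proof}
We may assume that $\mathcal T$ is deterministic, has a one-way infinite tape with blank symbol $\square$, and never tries to leave it on the left. A configuration is a word of tape symbols with one state symbol inserted, followed by an end marker $\dashv$. Let $\gamma_0=\sq_0{\dashv}$. The machine is simulated by rules $\sq a\to b\sq'$ for moves to the right, $d\sq a\to\sq'db$ for moves to the left, and $\sq{\dashv}\to\sq\square{\dashv}$. At most one rule applies to a configuration, and no rule shortens it. Applying a rule to a configuration in either direction gives a configuration.

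Add a letter $\sharp$. Take the relation $\alpha=\sharp\beta$ for each rule $\alpha\to\beta$, and $\sharp g=g\sharp$ for every other letter $g$. If the rules can be applied forever, starting from $\gamma_0$, then $\gamma_0$ is congruent to words with arbitrarily many letters $\sharp$.

Suppose instead that they stop after $T$ steps in a configuration $\kappa$. Let $\gamma\equiv\gamma_0$ contain $n$ letters $\sharp$. By determinism and induction on the number of applied relations, deleting these letters leaves a configuration that reaches $\kappa$ in exactly $T-n$ steps. Hence $|\gamma|\leq|\kappa|+T$.
\end{proof}

\begin{lem}\label{lem:nilpotent}
Suppose that the class of $\gamma_0$ is finite. There is $n$ such that, for every rational $\delta\in(0,1)$, there is a multiplicative map $\rho$ from non-empty words to rational $n\times n$ matrices that respects $\equiv$, has $\rho(\gamma_0)\neq0$, and sends every letter to a matrix with entries in $[0,\delta]$.
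\end{lem}
\begin{proof}
Let $B$ be the set of congruence classes $\langle\beta\rangle$ such that $\alpha\beta\equiv\gamma_0$ for some $\alpha\in\Delta^*$. The set $B$ is finite, and so is each of its members. Let $h\langle\beta\rangle$ be the greatest length of a word in $\langle\beta\rangle$. On the vector space with basis $B$ define
\[
\rho(\alpha)\langle\beta\rangle=\delta^{\,h\langle\alpha\beta\rangle-h\langle\beta\rangle}\langle\alpha\beta\rangle\quad\text{if }\langle\alpha\beta\rangle\in B,
\]
and $\rho(\alpha)\langle\beta\rangle=0$ otherwise. This respects $\equiv$. It is multiplicative because $\langle\alpha\alpha'\beta\rangle\in B$ implies $\langle\alpha'\beta\rangle\in B$. The exponent is at least $1$ for non-empty $\alpha$. Finally, $\rho(\gamma_0)$ does not annihilate the class of the empty word.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:halting}]
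Take the presentation from Lemma~\ref{lem:post}. We use variables $x,x',x'',r,s$ and $z_g$ for $g\in\Delta$. The walk of a letter $g$ is $(x,z_g,x',x'',x)$. The walk $\pi_\alpha$ of a non-empty word $\alpha$ runs through the walks of its letters in order. The set $\Sigma$ consists of the following atoms, where each occurrence of a ladder has its own new variables.
\begin{enumerate}[label=(B\arabic*)]
\item $x\ind x'$ and $r\ind_sx$.
\item $\Eq(\pi_\alpha,\pi_\beta)$ for every relation $\alpha=\beta$.
\item For every letter $g$, a ladder along $\pi_g$ with foot $s$ and top $y_g$, a new variable $y_g^+$, and the atoms $y_g^+\ind_{y_g}s$, \ $r\ind_{y_g^+}s$ and $y_g\ind_rx$.
\item A ladder along $\pi_{\gamma_0}$ with foot $r$ and top $y_*$.
\end{enumerate}
The conclusion $\sigma$ is $y_*\ind x$.

Assume that $\mathcal T$ does not halt, and consider random elements satisfying $\Sigma$. Put $T_\alpha=[\pi_\alpha]$, so that $T_{\alpha\beta}=T_\alpha T_\beta$. Since $x\ind x'$, Lemma~\ref{lem:operators} gives $\|T_g\|\leq\frac12$ for every letter $g$. By (B3) and Lemma~\ref{lem:ladder},
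\[
eT_g=[r,y_g^+][y_g^+,y_g][y_g,s][s,x]T_g=[r,y_g^+][y_g^+,y_g][y_g,x]=F_g\,e,
\]
where $F_g=[r,y_g^+][y_g^+,y_g][y_g,r]$. Hence for every word $\gamma$ there is an operator $F_\gamma$ with $eT_\gamma=F_\gamma e$. By (B2), $eT_\alpha=eT_\beta$ for every relation $\alpha=\beta$. Therefore
\[
eT_{\gamma\alpha\gamma'}=F_\gamma\,eT_\alpha T_{\gamma'}=F_\gamma\,eT_\beta T_{\gamma'}=eT_{\gamma\beta\gamma'}
\]
for all $\gamma,\gamma'\in\Delta^*$, where the empty word acts as the identity. It follows that $\|eT_{\gamma_0}\|=\|eT_\gamma\|\leq2^{-|\gamma|}$ for every $\gamma\equiv\gamma_0$. There are infinitely many such $\gamma$, so $eT_{\gamma_0}=0$. By (B4), $[y_*,x]=[y_*,r]\,eT_{\gamma_0}=0$, which means that $\sigma$ holds.

Now assume that $\mathcal T$ halts. Apply Lemma~\ref{lem:nilpotent} with $\delta=\eps^4$, and pad the matrices with zeros to a size $2^m-1$ that does not depend on $\eps$. Put
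\[
C(x,z_g)=\eps^{-3}\rho(g),\qquad C(z_g,x')=C(x',x'')=C(x'',x)=\eps I.
\]
Then $C(\pi_\alpha)=\rho(\alpha)$ for every word $\alpha$, so we may take the standard extension. It gives $C(y_g,s)=\eps^NI$ and $C(y_g,x)=\eps^{N+1}\rho(g)$. The matrix equations for the three additional atoms in (B3) are then satisfied by
\[
C(y_g^+,y_g)=C(r,y_g^+)=\eps I,\qquad C(y_g^+,s)=\eps^{N+1}I,\qquad C(y_g,r)=\eps^{-2}\rho(g).
\]
None of these pairs has been used before. All entries are $O(\eps)$, and distinct Markov atoms of $\Sigma$ have distinct sets of variables. For small $\eps$, Lemma~\ref{lem:glue} thus yields a positive $\Q$-team that satisfies all the Markov atoms. In it each variable is uniformly distributed, and $u\ind v$ holds exactly if $C(u,v)=0$. Since $C(x,x')=0$ and $C(y_*,x)=\eps^{2N+3}\rho(\gamma_0)\neq0$, this team is a counterexample.

Finally, consider the symmetric block matrix with diagonal blocks $I$ and off-diagonal blocks $C(u,v)$. For small $\eps$ it is positive definite, and hence the covariance matrix of a family of Gaussian vectors. The covariance of $u$ and $w$ given $v$ is $C(u,w)-C(u,v)C(v,w)$. So this family is a counterexample too.
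\end{proof}

\begin{cor}
Let $\mathcal C$ be any class of joint distributions that contains all positive multiteams, or all non-singular families of Gaussian vectors. The set of implications valid in $\mathcal C$ is $\Pi^0_1$-hard, already for atoms with at most three variables. Hence it is undecidable and has no sound and complete effective proof system. For positive multiteams, and for positive $\R$-teams, it is $\Pi^0_1$-complete.
\end{cor}
\begin{proof}
Theorem~\ref{thm:halting} reduces non-halting to validity in $\mathcal C$. In the last two cases the invalid implications are recursively enumerable. For multiteams one enumerates counterexamples. For real weights one enumerates the number of values and applies Tarski's decision procedure.
\end{proof}

\section{Positive Teams with Irrational Weights}\label{sec:golden}

The counterexamples of Section~\ref{sec:field} contain functional dependencies. We finally show that irrational weights can be unavoidable also for the conditional independence structure of a positive team.

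\begin{thm}\label{thm:golden}
There is an implication between disjoint atoms on 21 variables that holds in every multiteam, but fails in a positive $\R$-team in which every variable takes two values.
\end{thm}

Let us describe the argument informally. In a multiteam, conditional expectations have rational matrices. The eigenvalues of a positive semidefinite operator built from them therefore have only non-negative conjugates. We force two such eigenvalues to have the ratio $\varphi=(1+\sqrt5)/2$, whose conjugate is negative. Ladders provide the products in the equation $\varphi^2=\varphi+1$. The sum comes from a pair of independent variables, whose interaction term disappears on an eigenspace for the largest eigenvalue.

\begin{proof}
We use variables $x,r,s$ and two nodes $\bar u=u_0u_1$ and $\bar w=w_0w_1$. The conclusion is $u_0\ind w_0$, and the premises are the following.
\begin{enumerate}[label=(C\arabic*)]
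\item $u_0w_0\ind u_1w_1$.
\item $w_0\ind_xu_0$ and $w_1\ind_xu_1$.
\item $r\ind_sx$ and $\bar u\ind_rx$.
\item $\Eq\bigl((x,u_0,x,u_0,x),\ (x,\bar u,x,u_1,x)\bigr)$.
\item $\Eq\bigl((x,u_1,x,u_1,x,\bar u),\ (x,\bar u,\bar w,\bar u)\bigr)$.
\end{enumerate}
Each of (C4) and (C5) introduces seven variables, so there are 21 in total.

Suppose that a multiteam is a counterexample. Put
\[
f=[\bar u,x],\qquad L=f^*f,\qquad L_i=[x,u_i][u_i,x]=f^*P_{u_i}f,\qquad T=[\bar u,\bar w][\bar w,\bar u].
\]
By Lemma~\ref{lem:ladder} we have $eL_0^2=eLL_1$ and $eL_1^2f^*=ef^*T$. By (C3), $f=[\bar u,r]e$. So the kernel of $e$ is contained in that of $f$, and $e$ is injective on $\im f^*$. The images of $L_0$, $L_1$ and $L$ lie in $\im f^*$. We may thus cancel $e$ and obtain
\begin{equation}\label{eq:golden}
L_0^2=LL_1,\qquad L_1^2f^*=f^*T.
\end{equation}
By (C1) there are orthogonal decompositions
\[
H_{\bar u}=H_{u_0}\oplus H_{u_1}\oplus(H_{u_0}\otimes H_{u_1}),\qquad T=T_0\oplus T_1\oplus(T_0\otimes T_1),
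\]
where $T_i=[u_i,w_i][w_i,u_i]$. Let $\lambda=\max(\|T_0\|,\|T_1\|)$. Then $0<\lambda\leq1$, because the conclusion fails. Choose $i$ and a non-zero $\xi\in H_{u_i}$ with $T_i\xi=\lambda\xi$, and put $\zeta=f^*\xi=[x,u_i]\xi$. By (C2) we have $[w_i,x]\zeta=[w_i,u_i]\xi\neq0$, so $\zeta\neq0$.

The second equation in \eqref{eq:golden} gives $L_1^2\zeta=\lambda\zeta$. Since $L_1$ is positive semidefinite, it follows that $L_1\zeta=\mu\zeta$ for $\mu=\sqrt\lambda$. The adjoint of the same equation gives $Tf\zeta=\lambda f\zeta$.

We claim that $\lambda<1$. Otherwise $L_1\zeta=\zeta$, which means that $\zeta\in H_{u_1}$. Then $L\zeta=\zeta$, and \eqref{eq:golden} yields $L_0^2\zeta=\zeta$, so that also $\zeta\in H_{u_0}$. This is impossible because $u_0\ind u_1$.

Hence $\|T_0\otimes T_1\|\leq\lambda^2<\lambda$, and $f\zeta$ lies in $H_{u_0}\oplus H_{u_1}$. Consequently $L\zeta=L_0\zeta+L_1\zeta$. The first equation in \eqref{eq:golden} now gives $L_0^2\zeta=\mu L_0\zeta+\mu^2\zeta$, that is,
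\[
(L_0+\varphi^{-1}\mu I)(L_0-\varphi\mu I)\zeta=0.
\]
The first factor is positive definite. So $\varphi\mu$ is an eigenvalue of $L_0$, while $\mu$ is an eigenvalue of $L_1$.

In a basis of $H_x$ consisting of functions with rational values, $L_0$ and $L_1$ have rational matrices. All algebraic conjugates of $\mu$ and of $\varphi\mu$ are thus non-zero eigenvalues of positive semidefinite operators, and hence positive real numbers. But some automorphism of the field of algebraic numbers sends their ratio $\varphi$ to $-\varphi^{-1}$. This contradiction shows that the implication holds in all multiteams.

It remains to construct the real counterexample. Let $m=1$ and $N=5$, and put $b=\eps^{N+4}$ and $a=\sqrt\varphi\,b$. Order the coordinate sets of $\bar u$ as $\{u_0\},\{u_1\},\{u_0,u_1\}$, and likewise for $\bar w$. Define
\begin{gather*}
C(x,\bar u)=(a,b,0),\qquad C(r,\bar u)=\eps^{-N-3}(a,b,0),\\
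C(\bar u,\bar w)=\operatorname{diag}(b^2,b^2,b^4),\qquad C(x,w_0)=b^2/a,\qquad C(x,w_1)=b.
\end{gather*}
The two walks in (C4) have the products $a^4$ and $(a^2+b^2)b^2$, which are equal. Both walks in (C5) have the product $b^4(a,b,0)$. We may thus take the standard extension. The matrix equations for (C2) and (C3) hold as well, and all entries are $O(\eps)$.

The ladder atoms $s\ind_xu_0$ and $s\ind_xu_1$ follow from the ladder atom $s\ind_x\bar u$, so we omit them. The remaining atoms in (C2)--(C5) are separated. Indeed, consecutive nodes of a walk are disjoint, a ladder variable other than the foot occurs only with its own nodes $v_j$ and $v_{j+1}$, and only the atoms (C2) contain $x$ together with some $w_i$. For small $\eps$, Lemma~\ref{lem:glue} gives a positive team that satisfies (C2)--(C5). Its marginal on $\bar u\bar w$ is proportional to
\[
(1+b^2u_0w_0)(1+b^2u_1w_1).
\]
So (C1) holds and $u_0\ind w_0$ fails.
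\end{proof}

\begin{cor}
There is a strictly positive distribution of 21 bits whose conditional independence structure is not that of any distribution with rational probabilities, on any finite sets of values.
\end{cor}

\subsection*{An open problem:}
Theorem~\ref{thm:golden} exploits the fact that the golden ratio has a negative conjugate. We do not know whether Theorem~\ref{thm:universal} holds in full for positive teams, so that their laws also determine the entire existential theory of the field of weights.

\end{document}
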